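# Irreducibility and independence of monodromy for polarized automorphic Galois representations in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a regular algebraic, polarizable, cuspidal automorphic representation of $\mathrm{GL}_n$ over a totally real or CM field. We prove that its $\ell$-adic Galois representations are irreducible for a set of primes $\ell$ of density one, with no hypothesis on $n$ or on the weight. We also prove that their connected monodromy group is independent of $\ell$ on such a set. When that group is of type $A$, both statements hold at every prime.

## 1. Introduction

Let $F$ be a totally real or imaginary CM field, and let $\pi$ be a regular algebraic, polarizable, cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_F)$. To each prime $\ell$ and each isomorphism $\iota:\overline{\mathbb Q}_\ell\to\mathbb C$ is attached a semisimple representation $r_{\pi,\iota}:G_F\to\mathrm{GL}_n(\overline{\mathbb Q}_\ell)$. We say that $\iota$ lies above $\ell$. Let $G_\iota\subset\mathrm{GL}_n(\mathbb C)$ be the Zariski closure of the image of $\iota\circ r_{\pi,\iota}$.

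Two standard conjectures predict that $r_{\pi,\iota}$ is irreducible and that $G_\iota^\circ$ does not depend on $\iota$.

### Previous results

Irreducibility is known in the following cases.

* For all $\ell$, if $n\le3$ and $F$ is totally real (Ribet, Taylor, Blasius–Rogawski).
* For all but finitely many $\ell$, if $n\le 6$ (Hui [Hui2], after density-one results of Calegari–Gee and Xia [Xia]).
* For a set of $\ell$ of density one, if the weight is extremely regular [BLGGT].
* For a set of $\ell$ of positive density, in general (Patrikis–Taylor [PT]).
* For a set of $\ell$ of density one, if $4\nmid n$ or $n/4$ is prime. Feng and Whitmore [FW] proved this when $7\nmid n$, and Dai [Dai] removed that restriction.

Thus the density-one problem remained open for $n=16,24,32,36,\dots$. Feng and Whitmore identify two obstacles. Tensor factors of $r_{\pi,\iota}$ were not known to be odd, and hypothetical summands need not be polarized.

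For monodromy, the rank and component group [Ser] and the semisimple rank [Hui1] are independent of $\iota$. There are density-one results under irreducibility hypotheses [LP, AG], and results for connected monodromy groups of type $A_1$ under further hypotheses [HL].

### New results

**Theorem A.** *For every $\pi$ as above there is a set $\mathcal L$ of rational primes of Dirichlet density one with the following properties.*

1. *For every $\iota$ above $\ell\in\mathcal L$, the representation $r_{\pi,\iota}$ is irreducible, and so is $\bar r_{\pi,\iota}|_{G_{F(\zeta_\ell)}}$.*
2. *The groups $G_\iota^\circ$, for $\iota$ above $\mathcal L$, are all conjugate in $\mathrm{GL}_n(\mathbb C)$ to one group $G_\pi$.*

**Theorem B.** *Suppose that every simple factor of $G_\pi$ is of type $A$. Then for every $\ell$ and every $\iota$, the representation $r_{\pi,\iota}$ is irreducible and $G_\iota^\circ$ is conjugate to $G_\pi$.*

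**Corollary C.** *Let $X$ be a smooth projective variety over a totally real field $F$. Suppose that all Hodge numbers of $H^i(X)$ are at most $1$. Then the connected monodromy group of $H^i(X_{\overline F},\mathbb Q_\ell)$, extended to $\mathbb C$ and taken up to conjugacy, is independent of $\ell$ in a set of density one.*

Outside type $A$ we do not prove that the exceptional set of primes is empty, or even finite.

### Method

We start from the idea behind Dieulefait's uniformity theorem for Siegel modular forms [Die]. By potential automorphy, a piece of one member of a compatible system lies in a compatible system of its own. That new system then constrains every other member. We apply this to inducing representations, to tensor factors, and to the summand containing the extreme weights. The first two applications follow the plan of [Xia] and [FW]. Two further arguments make the plan work in every dimension.

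First, the vanishing of the adjoint Selmer group forces each complex conjugation to act by $-1$ on a Cartan subalgebra of the monodromy Lie algebra (§4). This makes all tensor factors odd, and reduces the problem to simple monodromy.

Second, in the simple case we show that the Weyl group cannot shrink on a set of primes of positive density (§6). The use of many independent Frobenius splitting fields comes from Larsen–Pink [LP], and was applied to $G_2$ in [Dai]. We combine it with Springer's theory of eigenspaces in reflection cosets. The outcome is that the extreme weights lie in a single summand, which is then automatically polarized.

## 2. Conventions and quoted results

We take $\overline{\mathbb Q}\subset\mathbb C$, with complex conjugation $c_\infty$. Each $\iota$ determines a decomposition group $D_\iota\subset G_{\mathbb Q}$. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$ through $\iota$ when convenient.

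A *compatible system* $\mathcal R=(r_\iota)$ of a number field $K$ is a weakly compatible system in the sense of [BLGGT, §5.1], with coefficient field embedded in $\mathbb C$. It has Frobenius polynomials $P_v$ for $v$ outside a finite set $S$. It is *automorphic* if it is $(r_{\pi,\iota})$ for some $\pi$ as in §1. It is *connected* if all its monodromy groups are connected.

A representation is *regular* if its $\tau$-Hodge–Tate weights are distinct for each embedding $\tau$. It is *strongly irreducible* if it is irreducible on every open subgroup.

Let $F$ be imaginary CM. We call $r:G_F\to\mathrm{GL}(V)$ *odd polarized* if there is a character $\mu$ of $G_{F^+}$ with the following property. For every complex conjugation $c$, we have $\mu(c)=-1$, and there is a nondegenerate **symmetric** form $\langle\, ,\rangle_c$ on $V$ whose adjoint $A\mapsto A^*$ satisfies
$$r(cgc)=\mu(g)\,(r(g)^*)^{-1}\qquad(g\in G_F).\tag{2.1}$$
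If $r$ is irreducible, the action on $\operatorname{ad}r=\operatorname{End}V$ extends to $G_{F^+}$, each $c$ acting by $A\mapsto -A^*$.

We use the following results.

**(F1)** [BLGGT, Thm. 2.1.1], [PT, §1]. An automorphic system is regular and pure. Its members are odd polarized if $F$ is imaginary. For $v\notin S$ dividing $\ell$, the crystalline Frobenius has characteristic polynomial $P_v$. The coefficient field can be taken to be a Galois CM field over whose completions all members are defined.

**(F2)** [Ser], [Hui1, Thm. 3.19, Rem. 3.22]. In a compatible system, the kernel of $G_K\to G_\iota/G_\iota^\circ$ and the semisimple rank of $G_\iota^\circ$ are independent of $\iota$.

**(F3)** [BLGGT, Prop. 5.3.2]. For a regular compatible system of $K$, there is a density-one set of $\ell$ above which every irreducible subrepresentation $s$ of $r_\iota$ has $\bar s|_{G_{K(\zeta_\ell)}}$ irreducible.

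**(F4)** [BLGGT, Lemma 1.4.3, Thms. 4.5.1 and 5.5.1]. Let $F$ be imaginary CM, and let $\ell\ge2(m+1)$ be unramified in $F$. Let $s:G_F\to\mathrm{GL}_m(\overline{\mathbb Q}_\ell)$ satisfy:

* $s$ is almost everywhere unramified, odd polarized and regular;
* $\bar s|_{G_{F(\zeta_\ell)}}$ is irreducible;
* at each $v\mid\ell$, $s$ is the twist by a de Rham character of a crystalline representation whose $\tau$-Hodge–Tate weights differ by at most $\ell-2$, for each $\tau$.

Then, given $\iota$, $s$ is the $\iota$-member of a compatible system of $F$ which becomes automorphic over a finite CM extension.

**(F5)** [PT, Thm. 1.7]. An automorphic system has a CM coefficient field $M$ and a density-one set of $\ell$ with the following property. For $\iota$ above this set, $r_\iota$ is irreducible whenever the prime of $M$ defined by $\iota$ is fixed by complex conjugation.

**(F6)** [Tho]; see also [All, NT]. If $F$ is imaginary CM and $r_{\pi,\iota}|_{G_{F(\zeta_{\ell^\infty})}}$ is irreducible, then $H^1_f(F^+,\operatorname{ad}r_{\pi,\iota})=0$.

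**(F7)** [LP, Prop. 8.9]. For a connected compatible system of $\mathbb Q_\ell$-linear representations with rational Frobenius polynomials, the monodromy group over $\mathbb Q_\ell$ is unramified for a density-one set of $\ell$.

**(F8)** [How, Thm. 4.6.3]. Up to duality, the nontrivial irreducible representations of simple Lie algebras with all weight multiplicities one are:

* $\operatorname{Sym}^k$ and $\Lambda^k$ of the standard representation of $\mathfrak{sl}_m$;
* the standard representations of types $B,C,D$, and the spin and half-spin representations;
* one representation each of $C_3,G_2,E_6,E_7$, of dimensions $14,7,27,56$.

By Sen's theorem, the $\tau$-Sen operator lies in the monodromy Lie algebra after extension of scalars. Hence **in a regular representation, the weights of a maximal torus of the monodromy group have multiplicity one**. We use this throughout.

## 3. Frobenius tori and uniformity

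Say that a system of $K$ is *of automorphic origin* if it is obtained from automorphic systems by conjugating coefficients, restricting along field embeddings into $K$, and taking direct sums. Let $X_v\subset\overline{\mathbb Q}^\times$ be the group generated by the roots of $P_v$.

**Lemma 3.1** (Serre). *Let $\mathcal R$ be connected and of automorphic origin. There is a density-one set of places $v$, called generic, with the following property. For every $\iota$ above a prime $\ell$ with $v\nmid\ell$, the semisimple part of $r_\iota(\mathrm{Frob}_v)$ generates a Zariski dense subgroup of a maximal torus of $G_\iota$. Evaluation at Frobenius identifies the character group of this torus with $X_v$.*

*Proof.* It suffices to consider unramified $v$ of degree one, of residue characteristic $p$ say. The roots $\alpha_i$ of $P_v$ are Weil numbers of fixed weights and bounded degree. They are units away from $p$. By (F1), their $p$-adic valuations are bounded by the Hodge–Tate weights, so they lie in a finite set independent of $v$.

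A product $\prod\alpha_i^{u_i}$ is a root of unity exactly when all its absolute values are $1$, and its order is then bounded. So the lattice of multiplicative relations among the $\alpha_i$ takes only finitely many values as $v$ varies.

Fix $\iota$ and a maximal torus $T\subset G_\iota$. The semisimple part of Frobenius therefore generates, up to conjugacy and Zariski closure, one of finitely many subgroups of $T$. The proper subgroups account for a proper closed conjugation-invariant subset of $G_\iota$. By Chebotarev they occur for a set of $v$ of density zero.

For the remaining $v$, the group $X_v$ is free of rank $\operatorname{rk}G_\iota$. Comparing two choices of $\iota$ shows that this rank is independent of $\iota$, and the lemma follows. ∎

For any connected system, and $v\notin S$ prime to $\ell$, let $\Phi_{v,\iota}(\mathcal R)\subset\overline{\mathbb Q}^\times$ be the set of eigenvalues $\ne1$ of $\mathrm{Frob}_v$ on $\operatorname{Lie}G_\iota$. For generic $v$ this is the root system of $G_\iota$, viewed inside $X_v$.

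Call $\mathcal R$ *uniform on* a set of primes $\mathcal L$ if the following holds over some finite extension where $\mathcal R$ is connected. There is a density-one set of places $v$ such that $\Phi_{v,\iota}$ is the same for all $\iota$ above primes $\ell\in\mathcal L$ with $v\nmid \ell$. The property persists under further finite extension.

**Lemma 3.2.**

1. *If $\mathcal R$ and $\mathcal R'$ are uniform on $\mathcal L$, so are $\mathcal R\oplus\mathcal R'$ and $\mathcal R\otimes\mathcal R'$.*
2. *If $\mathcal R$ is of automorphic origin and uniform on $\mathcal L$, then the groups $G_\iota^\circ$, for $\iota$ above $\mathcal L$, are conjugate.*

*Proof.* (1) We may assume that $\mathcal R\oplus\mathcal R'$ is connected. Each simple ideal of its monodromy Lie algebra acts faithfully on at least one summand, and also on the tensor product. Hence
$$\Phi_{v,\iota}(\mathcal R\oplus\mathcal R')=\Phi_{v,\iota}(\mathcal R\otimes\mathcal R')=\Phi_{v,\iota}(\mathcal R)\cup\Phi_{v,\iota}(\mathcal R').$$

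(2) Given $\iota,\iota'$, choose a generic $v$ with $\Phi_{v,\iota}=\Phi_{v,\iota'}$. The two groups then have the same character lattice and roots, and their given representations have the same weights. The coroots also agree, because at most one reflection negates a given vector and preserves a given finite spanning set. So the groups are isomorphic, by an isomorphism matching the characters of their given representations. ∎

## 4. Complex conjugation on the monodromy algebra

In §§4–6, $F$ is imaginary CM and $\mathcal R$ is an automorphic system of $F$ of rank $n\ge2$. Let $L/F$ be the extension cut out by the component group (F2). Let $F^\flat\supset F$ be the maximal CM subfield of $L$. The group $G_{F^\flat}$ is generated by $G_L$ and the products $cc'$ of two complex conjugations.

Fix a density-one set $\mathcal L_0$ of primes $\ell\ge2(n+1)$ such that:

* $\ell$ is unramified in $L$ and prime to $S$;
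* any two Hodge–Tate weights of $\mathcal R$ differ by at most $\ell-2$;
* the conclusion of (F3) holds for $\mathcal R|_{G_{F'}}$, for every field $F\subset F'\subset L$.

Call $\iota$ **good** if it lies above $\mathcal L_0$ and $r_\iota$ is irreducible. Good $\iota$ exist by (F5).

For any $\iota$, write $r=r_\iota$ and $G=G_\iota$, and let $V$ be the underlying space. Let $\mathfrak g\subset\operatorname{End}V$ be the sum of $\operatorname{Lie}G$ and the scalars. By (2.1), $\mathfrak g$ is stable under $A\mapsto-A^*$.

**Proposition 4.1.** *Let $\iota$ be good. For every complex conjugation $c$, there is a Cartan subalgebra $\mathfrak t_c\subset\mathfrak g$ on which $c$ acts by $-1$. Its weight lines in $V$ are pairwise orthogonal and non-isotropic for $\langle\, ,\rangle_c$.*

*Proof.* The representation $r$ is irreducible on $G_{F(\zeta_\ell)}$, and $n<\ell$. By Clifford theory it stays irreducible on $G_{F(\zeta_{\ell^\infty})}$. So (F6) applies.

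For a $G_{F^+}$-submodule $A\subset\operatorname{ad}r$, put
$$e(A)=\sum_{\tau:F^+\to\overline{\mathbb Q}_\ell}\#\{\text{negative $\tau$-Hodge–Tate weights of }A\}-\sum_{v\mid\infty}\dim A^{c_v}.$$
Weights are counted with multiplicity, and the cyclotomic character has weight $-1$. The Poitou–Tate formula for Bloch–Kato Selmer groups [FPR, II.2.2] reads
$$h^1_f(A)-h^1_f(A^\vee(1))=h^0(A)-h^0(A^\vee(1))+e(A).$$
Since $\operatorname{ad}r$ is semisimple, $A$ is a direct summand, so $h^1_f(A)=0$. Purity gives $h^0(A^\vee(1))=0$. Hence $e(A)\le0$.

Now $e(\operatorname{ad}r)=0$, because every term in both sums equals $n(n-1)/2$. For the first sum this is regularity, and for the second it is the symmetry of the forms. Applying the inequality to $\mathfrak g$ and to a complement of $\mathfrak g$ gives $e(\mathfrak g)=0$.

Each Sen operator has distinct eigenvalues on $V$, so it is regular in $\mathfrak g$. Thus $\mathfrak g$ has $(\dim\mathfrak g-\operatorname{rk}\mathfrak g)/2$ negative weights at each $\tau$. Write $\mathfrak g=\mathfrak k_v\oplus\mathfrak p_v$ for the $+1$ and $-1$ eigenspaces of $c_v$. Then
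$$0=2e(\mathfrak g)=\sum_{v\mid\infty}\bigl(\dim\mathfrak p_v-\dim\mathfrak k_v-\operatorname{rk}\mathfrak g\bigr).$$

Let $\mathfrak a_v\subset\mathfrak p_v$ be a maximal toral subspace, with centralizer $\mathfrak m_v$ in $\mathfrak k_v$. The standard identity for involutions [KR] gives
$$\dim\mathfrak p_v-\dim\mathfrak k_v=\dim\mathfrak a_v-\dim\mathfrak m_v\le\operatorname{rk}\mathfrak g .$$
Equality must hold for every $v$, so each $\mathfrak a_v$ is a Cartan subalgebra. Its elements are self-adjoint and its weights on $V$ are distinct. This gives the last assertion. ∎

**Corollary 4.2.** *Let $\iota$ be good, and let $Z$ be the centralizer of $\mathfrak g$ in $\mathrm{GL}(V)$. Then $r(G_{F^\flat})\subset G^\circ Z$.*

*Proof.* Cartan subalgebras are conjugate, and an automorphism of $\mathfrak g$ fixing one pointwise is inner. So by Proposition 4.1, each product $cc'$ acts on $\mathfrak g$ by an inner automorphism. The same is true of $G_L$. ∎

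## 5. Spreading out the pieces of a good member

**Proposition 5.1.** *Suppose that $\iota$ is good and $r_\iota$ is not strongly irreducible. Then $\mathcal R=\operatorname{Ind}_{G_{F_1}}^{G_F}\mathcal S$, where $F_1\ne F$ is CM and $\mathcal S$ is a compatible system which becomes automorphic over a finite CM extension.*

*Proof.* The irreducible $\mathfrak g$-submodules of $V$ are pairwise non-isomorphic, and $G_F$ permutes them transitively. Let $U$ be one of them, with stabilizer $G_{F_1}$ acting through $s$. Then $r=\operatorname{Ind}s$ and $F_1\neq F$. By Corollary 4.2, $F_1\subset F^\flat$, so $F_1$ is CM.

For each $c$, the space $U$ is a sum of weight lines of $\mathfrak t_c$, so $\langle\, ,\rangle_c$ is nondegenerate on $U$. Hence $s$ is odd polarized. The other hypotheses of (F4) hold by the choice of $\mathcal L_0$.

Let $\mathcal S$ be the resulting system. Then $\operatorname{Ind}\mathcal S$ and $\mathcal R$ agree at $\iota$, so they agree everywhere by Chebotarev. ∎

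Now suppose that $\iota$ is good and $r$ is strongly irreducible. By Corollary 4.2, the projective image of $G_{F^\flat}$ lies in the adjoint group of $G^\circ$. So every irreducible $\mathfrak g^{\rm der}$-module $U$ gives a projective representation $p_U:G_{F^\flat}\to\mathrm{PGL}(U)$.

**Proposition 5.2.** *In this situation, assume one of the following.*

1. *$\mathfrak g^{\rm der}=\mathfrak g_1\oplus\mathfrak g_2$, and $V=U\otimes U'$ is the corresponding tensor decomposition.*
2. *$\mathfrak g^{\rm der}=\mathfrak{sl}(U)$, and $V$ is $\operatorname{Sym}^kU$ or $\Lambda^kU$.*

*Then $p_U$ has a lift $s:G_{F^\flat}\to\mathrm{GL}(U)$ satisfying the hypotheses of* (F4).

*Proof.* Put $m=\dim U\le n<\ell$. Since $\ell\nmid m$, every $\ell$-adic character is an $m$-th power times a character of finite order. By Tate's lifting theorem (see [Pat]), $p_U$ has a continuous lift $s_0$ which is almost everywhere unramified. After twisting, we may assume that $\det s_0$ has finite order.

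We view $\operatorname{End}U$ as a submodule of $\operatorname{ad}r$. In case 1 it is the algebra generated by $\mathfrak g_1$, and in case 2 it is $\mathfrak g$.

*Every lift $s$ is odd polarized.* A complex conjugation $c$ exchanges opposite root spaces of $\mathfrak t_c$. So it preserves each simple ideal of $\mathfrak g$, and hence preserves $\operatorname{End}U$.

It acts there by $A\mapsto-A^\dagger$, where $\dagger$ is an anti-involution of the algebra $\operatorname{End}U$. This is clear in case 1. In case 2, an automorphism of $\mathfrak{gl}_m$ equal to $-1$ on diagonal matrices has the form $A\mapsto-DA^tD^{-1}$ with $D$ diagonal.

Thus $\dagger$ is the adjoint for a nondegenerate form $(\, ,)_c$ on $U$, unique up to a scalar. The algebra $\mathfrak t_c\cap\mathfrak g^{\rm der}$ acts on $U$ by self-adjoint operators with distinct weights. Its weight basis is therefore orthogonal, and $(\, ,)_c$ is symmetric.

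Fix $c$. Comparing adjoint actions gives $s(cgc)=\nu(g)(s(g)^\dagger)^{-1}$ for a character $\nu$ of $G_{F^\flat}$. Applying this identity twice gives $\nu(cgc)=\nu(g)$. So $\nu$ extends to $G_{F^\flat}\rtimes\langle c\rangle$ with $\nu(c)=-1$.

For another complex conjugation $c'$, the form $(x,s(cc')y)_c$ satisfies (2.1) for $c'$, with the same $\nu$. Its adjoint is the anti-involution attached to $c'$, so this form is symmetric as well. This says that $s(cc')^\dagger=s(cc')$, whence $\nu(cc')=1$ and $\nu(c')=-1$.

*The conditions at $\ell$.* For $v\mid\ell$, the representation $s_0\otimes s_0^\vee\subset\operatorname{ad}r$ is crystalline at $v$. Di Matteo [DM] proved that if a tensor product is crystalline, then each factor is a twist of a crystalline representation. So locally $s_0=s_v\otimes\chi_v$, with $s_v$ crystalline and $\chi_v$ a character.

In both cases, a difference of two distinct torus weights of $U$ is a difference of two distinct torus weights of $V$. Hence the $\tau$-Hodge–Tate weights of $s_v$ are distinct and differ by at most $\ell-2$.

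Let $a_\tau$ be the $\tau$-Sen weight of $\chi_v$. The $\tau$-Sen weights of $s_0$ sum to zero, so $a_\tau\in\frac1m\mathbb Z$. The character $\nu$ attached to $s_0$ has finite order, so $a_{\tau c}\equiv-a_\tau\pmod{\mathbb Z}$. Choose $b_\tau\equiv a_\tau \pmod{\mathbb Z}$ with $b_{\tau c}=-b_\tau$.

Since $F^\flat$ is CM, it has an algebraic Hecke character $\eta$ with Hodge–Tate weights $mb_\tau$. Choose $\psi$ with $\psi^m\eta^{-1}$ of finite order, and put $s=s_0\otimes\psi^{-1}$. Each $\chi_v\psi^{-1}$ is a character with integral Sen weights, hence is de Rham.

*Residual irreducibility.* Up to a twist, $r|_{G_{F^\flat}}$ is a tensor product with factor $s$, or a symmetric or exterior power of $s$ of dimension $n\ge2$. If $\bar s$ were reducible on $G_{F^\flat(\zeta_\ell)}$, then $\bar r$ would be too. This is excluded by the choice of $\mathcal L_0$. ∎

## 6. The simple case

This section proves the following.

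**Theorem 6.1.** *Suppose that for every good $\iota$, the representation $r_\iota$ is strongly irreducible and $\mathfrak g^{\rm der}$ is simple. Then there is a density-one set $\mathcal L$ such that every $\iota$ above $\mathcal L$ is good and $\mathcal R$ is uniform on $\mathcal L$.*

### 6.1. Two lemmas on reflection groups

Write $\mathrm{ref}(W)$ for the number of reflections in a group $W$. Write $W(C_m)$ for the group of signed permutations of a basis $e_1,\dots,e_m$. Write $W(D_m)$ for its subgroup with an even number of sign changes.

**Lemma 6.2.** *Let $\Omega$ be the weight set of a representation in* (F8), *with Weyl group $W$. Let $\Gamma$ be the group of linear automorphisms of $\Omega$, and $\Gamma^+$ the subgroup generated by reflections. Then one of the following holds.*

* (a) *$W=\Gamma^+$ and $\Gamma\subset\{\pm1\}W$.*
* (b) *$\Omega=\{\pm e_1,\dots,\pm e_m\}$ with $m\ge3$, $\Gamma=W(C_m)$ and $W=W(D_m)$.*

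*Proof.* The finite group $\Gamma$ contains the irreducible group $W$, so it consists of isometries. It preserves the root lattice, which is generated by differences of weights. Isometries of the root lattice preserve the roots, except in type $C_4$. In that type only the standard representation occurs, and $\Gamma=W$.

So $\Gamma/W$ is the group of diagram automorphisms fixing the highest weight. By (F8) it is nontrivial in only two cases.

The first is the standard representation of $D_m$, including $\Lambda^2$ of $\mathfrak{sl}_4$ and the triality images for $D_4$. This gives (b).

The second is $\Lambda^k$ of $\mathfrak{sl}_{2k}$ with $k\ge3$, where $\Gamma=\{\pm1\}S_{2k}$. A permutation $w$ has eigenvalue $-1$ with multiplicity at most $k<2k-2$. So $-w$ is never a reflection, and (a) holds. ∎

**Lemma 6.3** (after Springer [Spr]). *Let $W\subset\mathrm{GL}(Y)$ be a finite reflection group on a rational vector space $Y$. Let $a\in\mathrm{GL}(Y)$ have finite order and normalize $W$. Then the least common multiple of the characteristic polynomials of the elements of $Wa$ has degree $\dim Y+\mathrm{ref}(W)$.*

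*Proof.* Choose basic invariants $f_i$ of $W$ over $\mathbb C$, of degrees $d_i$, with $f_i\circ a=\varepsilon_if_i$. A vector $y$ lies in the $\zeta$-eigenspace of some element of $Wa$ exactly when $ay\in W\zeta y$. This means that $(\varepsilon_i-\zeta^{d_i})f_i(y)=0$ for all $i$.

The map $(f_i)$ is finite and surjective. So the largest such eigenspace has dimension $\#\{i:\zeta^{d_i}=\varepsilon_i\}$. Summing over $\zeta$ gives $\sum d_i=\dim Y+\mathrm{ref}(W)$. ∎

### 6.2. Comparing and prescribing Frobenius tori

Let $M$ be a Galois CM coefficient field as in (F1), containing the field of (F5). Put
$$\widetilde{\mathcal R}=\bigoplus_{\sigma\in\mathrm{Gal}(M/\mathbb Q)}\sigma\mathcal R .$$
Its $\ell$-adic member has a $\mathbb Q_\ell$-form, obtained by restriction of scalars from $M\otimes\mathbb Q_\ell$. Each summand $(\sigma\mathcal R)_\iota$ is $r_{\iota'}$ for some $\iota'$ above the same prime.

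Choose a finite extension $K/L$ over which $\widetilde{\mathcal R}$ is connected, and let $\mathbf G_\ell$ be the monodromy group of $G_K$ over $\mathbb Q_\ell$. Let $\mathcal L_1\subset\mathcal L_0$ be a density-one set on which (F5) applies and $\mathbf G_\ell$ is unramified (F7).

From now on $v$ denotes a place of $K$ that is generic for $\widetilde{\mathcal R}$. Whenever $v$ and $\iota$ occur together, $v\nmid\ell$ is understood. The group $X_v$ of $\widetilde{\mathcal R}$ is $G_{\mathbb Q}$-stable, and we write it additively. Define:

* $N_v$, the Galois number field generated by $X_v$;
* $E_v\subset X_v$, the set of $n$ roots of the Frobenius polynomial of $\mathcal R$ at $v$;
* $Y_v\subset X_v\otimes\mathbb Q$, the span of the differences of elements of $E_v$;
* $\Omega_v\subset Y_v$, the translate of $E_v$ with barycentre $0$;
* $\Gamma_v\subset\mathrm{GL}(Y_v)$, the stabilizer of $\Omega_v$;
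* $W_{v,\iota}\subset\Gamma_v$, the Weyl group of $G_\iota^\circ$.

The roots of $G_\iota^\circ$ lie in $Y_v$, so $W_{v,\iota}$ is a reflection group on $Y_v$. The group $G_M$ acts on $Y_v$ through $\Gamma_v$. By purity, $c_\infty$ acts by $-1$ on every conjugate $\sigma Y_v$.

The Frobenius torus $T_v\subset\mathbf G_\ell$ is defined over $\mathbb Q_\ell$, and the identification $X^*(T_v)=X_v$ is $D_\iota$-equivariant. Let $\widetilde W$ be the geometric Weyl group of $\mathbf G_\ell$, acting on $X_v$. It preserves each $\sigma E_v$, acts on $Y_v$ through $W_{v,\iota}$, and is normalized by $D_\iota$.

Any two maximal tori are conjugate over $\overline{\mathbb Q}_\ell$. This gives the following.

> **(T)** Given $\iota,v,v'$, there is an isomorphism $j:X_v\to X_{v'}$ carrying $\sigma E_v$ to $\sigma E_{v'}$ for all $\sigma\in G_{\mathbb Q}$, and $W_{v,\iota}$ to $W_{v',\iota}$. It satisfies $j^{-1}gj\in\widetilde Wg$ for all $g\in D_\iota$.

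In particular, the isomorphism class of $(Y_v,\Omega_v)$ is independent of $v$. So is the group
$$\Sigma=\{\sigma\in G_{\mathbb Q}:\sigma Y_v=Y_v\}\supset G_M .$$

**Lemma 6.4.** *Let $\ell_1,\dots,\ell_t$ be distinct primes, and let $T_i\subset\mathbf G_{\ell_i}$ be maximal tori over $\mathbb Q_{\ell_i}$. There is a generic $v$ whose Frobenius torus in $\mathbf G_{\ell_i}$ is $\mathbf G_{\ell_i}(\mathbb Q_{\ell_i})$-conjugate to $T_i$ for all $i$.*

*Proof.* Let $O_i$ be the set of regular elements of $\mathbf G_{\ell_i}(\mathbb Q_{\ell_i})$ that are rationally conjugate into $T_i$. It is open, and it meets every neighbourhood of $1$ in $\mathbf G_{\ell_i}^{\rm der}(\mathbb Q_{\ell_i})$.

Choose an open subgroup $H\subset G_K$ whose image $H_i$ in $\mathbf G_{\ell_i}(\mathbb Q_{\ell_i})$ is pro-$\ell_i$ for each $i$. Then $H$ surjects onto $\prod H_i$.

Each $H_i$ contains a neighbourhood of $1$ in the derived group, because a linear Lie algebra and its algebraic hull have the same derived algebra. So the preimage of $\prod O_i$ in $G_K$ is open and nonempty. Apply Chebotarev. ∎

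### 6.3. Frobenius fields with large Galois group

For good $\iota$, Lemma 6.2 applies to $(\Omega_v,W_{v,\iota})$. We say that $\iota$ has type (a) or (b) accordingly. By (T), this does not depend on $v$.

Let $N\supset M$ be a finite Galois extension of $\mathbb Q$. Call $\iota$ *$N$-special* if it lies above a prime $\ell\in\mathcal L_1$ unramified in $N$, and its Frobenius in $\mathrm{Gal}(N/\mathbb Q)$ is $c_\infty$. Such $\iota$ exist above infinitely many $\ell$. For such an $\ell$, every prime of $M$ above $\ell$ is fixed by complex conjugation. So by (F5), **all** $\iota'$ above $\ell$ are good.

We distinguish two cases.

* **Case I.** For every $N$, there are $N$-special $\iota$ of type (a) above infinitely many primes. Put $W_v=\Gamma_v^+$.
* **Case II.** For some $N_*$, all $N_*$-special $\iota$ have type (b), except above finitely many primes. Put $W_v=W(D_m)\subset\Gamma_v$.

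In both cases $W_v$ is intrinsic to $\Omega_v$. In both cases, for every $N$, there are $N$-special $\iota$ with $W_{v,\iota}=W_v$ above infinitely many primes.

**Lemma 6.5.** *For every $N$ there is a generic $v$ with the following property. For each $w\in W_v$, some $h\in G_N$ acts as $w$ on $Y_v$ and trivially on every conjugate $\sigma Y_v\ne Y_v$.*

*Proof.* Fix a generic $v_0$, and enlarge $N$ to contain $N_{v_0}$. List the elements of $W_{v_0}$ as $w_1,\dots,w_t$. Choose $N$-special $\iota_1,\dots,\iota_t$ above distinct primes $\ell_i$, with $W_{v_0,\iota_i}=W_{v_0}$. Let $\varphi_i\in D_{\iota_i}$ be a Frobenius lift. It acts on $X_{v_0}$ as $c_\infty$, hence by $-1$ on each $\sigma Y_{v_0}$.

All $\iota'$ above $\ell_i$ are good. By the hypothesis of Theorem 6.1, each $\sigma Y_{v_0}$ is therefore the span of one irreducible component of the root system of $\mathbf G_{\ell_i}$. So some element $\tilde w_i$ of the Weyl group of $\mathbf G_{\ell_i}$ acts as $w_i$ on $Y_{v_0}$ and trivially on its other conjugates.

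The unramified group $\mathbf G_{\ell_i}$ has a maximal torus $T_i$ on whose characters $\varphi_i$ acts as $\tilde w_i\varphi_i$, after a geometric conjugation to $T_{v_0}$. To obtain it, apply Lang's theorem to the special fibre of a reductive model and lift the resulting torus. Choose $v$ as in Lemma 6.4 for these tori.

Put $h_i=\varphi_ic_\infty\in G_N$. It acts trivially on each $\sigma Y_v\neq Y_v$. It acts on $Y_v$ as $w_i$, under some isomorphism $(Y_v,\Omega_v)\cong(Y_{v_0},\Omega_{v_0})$ that may depend on $i$.

Let $B\subset W_v$ be the subgroup of elements realized as in the statement. We have shown that $B$ meets every $\Gamma_v$-conjugacy class contained in $W_v$.

In Case I, $\Gamma_v\subset\{\pm1\}W_v$, so $B$ meets every conjugacy class of $W_v$. By Jordan's lemma, $B=W_v$.

In Case II, Jordan's lemma shows that $B$ surjects onto $S_m$. Also $B$ contains one change of two signs, and hence all of them. So again $B=W_v$. ∎

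### 6.4. The Weyl group at most primes

**Proposition 6.6.** *For a density-one set of $\ell$, every $\iota$ above $\ell$ satisfies $W_{v,\iota}\supset W_v$.*

*Proof.* The numbers $d=\dim Y_v$, $\rho=\mathrm{ref}(W_v)$ and $\gamma=|\Gamma_v|$ do not depend on $v$. We first prove that $\mathrm{ref}(W_{v,\iota})\ge\rho$ above a density-one set.

Put $N^{(0)}=M$. Inductively, let $v_i$ be given by Lemma 6.5 for $N^{(i-1)}$, and put $N^{(i)}=N^{(i-1)}N_{v_i}$.

For $g\in G_{\mathbb Q}$, let $f(g)\ge1$ be minimal with $g^{f(g)}\in\Sigma$. Let $Q_i(g)$ be the characteristic polynomial of $g^{f(g)}$ on $Y_{v_i}$. Then $f(g)$ depends only on $g|_M$, and $Q_i(g)$ only on $g|_{N^{(i)}}$.

Call a set $\mathcal P$ of characteristic polynomials of finite-order elements of $\mathrm{GL}_d(\mathbb Q)$ *small* if its least common multiple has degree less than $d+\rho$. There are finitely many small sets. For each of them put
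$$C_k(\mathcal P)=\{g\in\mathrm{Gal}(N^{(k)}/\mathbb Q):Q_i(g)\in\mathcal P\text{ for }1\le i\le k\}.$$

*Step 1: $C_k(\mathcal P)$ has proportion at most $(1-1/\gamma)^k$.* Let $H_i\subset\mathrm{Gal}(N^{(i)}/N^{(i-1)})$ be the subgroup acting trivially on all $\sigma Y_{v_i}\ne Y_{v_i}$. Let $B_i\subset\Gamma_{v_i}$ be its image, and let $B_i^+$ be the subgroup generated by the reflections in $B_i$. By construction $B_i^+\supset W_{v_i}$. The group $\Sigma$ normalizes $H_i$, and hence $B_i^+$.

Take $g\in\mathrm{Gal}(N^{(i)}/\mathbb Q)$ and $h\in H_i$, and put $f=f(g)=f(hg)$. For $0<e<f$, the element $h$ acts trivially on $g^eY_{v_i}$. Therefore
$$(hg)^f|_{Y_{v_i}}=hg^f|_{Y_{v_i}} .$$
Apply Lemma 6.3 to the coset $B_i^+g^f$. Since $\mathcal P$ is small, some $h$ has $Q_i(hg)\notin\mathcal P$. This polynomial depends only on the image of $h$ in $B_i$. So $Q_i\notin\mathcal P$ on a proportion at least $1/\gamma$ of each coset $H_ig$.

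Each fibre of restriction to $N^{(i-1)}$ is a union of such cosets. The bound follows by induction on $k$.

*Step 2: counting primes.* The set $C_k(\mathcal P)$ is stable under conjugation by $\Sigma$. So the union of all its conjugates has proportion at most $[G_{\mathbb Q}:\Sigma](1-1/\gamma)^k$.

Let $\ell$ be unramified in $N^{(k)}$ and prime to $v_1,\dots,v_k$. Suppose that some $\iota$ above $\ell$ has $\mathrm{ref}(W_{v,\iota})<\rho$. Let $\varphi\in D_\iota$ be a Frobenius lift, and put $a=\varphi^{f(\varphi)}$. It preserves $Y_v$ and normalizes $W_{v,\iota}$.

By (T), the set $\mathcal P$ of characteristic polynomials of $W_{v,\iota}a$ on $Y_v$ is independent of $v$. By Lemma 6.3 it is small. Taking $v=v_1,\dots,v_k$ shows that $\varphi\in C_k(\mathcal P)$.

By Chebotarev, the primes $\ell$ admitting such an $\iota$ have upper density $O((1-1/\gamma)^k)$, with a constant independent of $k$. So they have density zero.

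*Step 3: from reflections to inclusion.* Suppose that $\mathrm{ref}(W_{v,\iota})\ge\rho$. In Case I, $W_{v,\iota}\subset\Gamma_v^+=W_v$, so the two groups are equal.

In Case II, $W_{v,\iota}$ is a reflection subgroup of $W(C_m)$ with at least $m(m-1)$ reflections. It is transitive on the coordinate axes, since otherwise it would have at most $(m-1)^2+1<m(m-1)$ reflections. Its image in $S_m$ is transitive and generated by transpositions, so it is $S_m$. In particular, every transposition lifts to a reflection in $W_{v,\iota}$.

Since there are more than $m(m-1)/2$ reflections, $W_{v,\iota}$ contains a change of one or two signs. It therefore contains all even sign changes, and so contains $W(D_m)$. ∎

### 6.5. The summand containing the extreme weights

The next step is the analogue of Dieulefait's argument.

**Proposition 6.7.** *If $\iota$ lies above $\mathcal L_0$ and $W_{v,\iota}\supset W_v$, then $\iota$ is good.*

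*Proof.* The group $W_v$ is the Weyl group of an irreducible representation with weight set $\Omega_v$. So it is transitive on the vertices of the convex hull of $\Omega_v$. Hence a single irreducible $\mathfrak g$-submodule $U\subset V$ contains all the weight lines belonging to vertices of the weight polytope. This description of $U$ does not depend on the Cartan subalgebra. Since $r_\iota(G_F)$ normalizes $\mathfrak g$, it preserves $U$.

The form $\langle\, ,\rangle_c$ identifies $V$, twisted by the automorphism $A\mapsto-A^*$ of $\mathfrak g$, with $V^\vee$. It must carry $U$ to the irreducible submodule of $V^\vee$ containing the vertices. That submodule is the annihilator of the $\mathfrak g$-stable complement of $U$. So $\langle\, ,\rangle_c$ is nondegenerate on $U$.

Thus the representation $s$ on $U$ is odd polarized. The choice of $\mathcal L_0$ gives the other hypotheses of (F4). So $s$ belongs to a potentially automorphic compatible system $\mathcal S=(s_{\iota'})$.

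Choose a good $\iota_0$. Pass to a finite extension $K'$ over which $\mathcal R\oplus\mathcal S$ is connected and of automorphic origin. Take a place $u$ that is generic for this sum and prime to both residue characteristics. Let $E$ and $E'$ be the sets of Frobenius eigenvalues of $\mathcal R$ and $\mathcal S$ at $u$. Looking at $\iota$, we see that $E'\subset E$, and that $E'$ contains every vertex of the convex hull of $E$ in $X_u\otimes\mathbb R$.

Now look at $\iota_0$. Let $H$ be the monodromy group of $(r_{\iota_0}\oplus s_{\iota_0})|_{G_{K'}}$. The sets $E$ and $E'$ are the weights of a maximal torus of $H$ on the two summands. The $H$-module $r_{\iota_0}$ is irreducible, and its highest weight $\beta$ is a vertex. So $\beta\in E'$, and no element of $E'\subset E$ is higher than $\beta$.

Hence $s_{\iota_0}$ contains the irreducible $H$-module of highest weight $\beta$, which has dimension $n$. Therefore $U=V$. ∎

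### 6.6. End of the proof of Theorem 6.1

By Propositions 6.6 and 6.7, there is a density-one set $\mathcal L\subset\mathcal L_1$ above which every $\iota$ is good and has $W_{v,\iota}\supset W_v$.

For good $\iota$, the root lattice is generated by the differences of elements of $E_v$. The roots are its primitive vectors that are negated by a reflection in $W_{v,\iota}$. So uniformity follows once we know that $W_{v,\iota}=W_v$ above all but finitely many primes of $\mathcal L$. In Case I this is already proved.

Assume Case II. We have $\Omega_v=-\Omega_v$, and $c_\infty$ acts by $-1$. So $G_{M^+}$ acts on $Y_v$ through $\Gamma_v$. This gives a character
$$\delta_v:G_{M^+}\to\Gamma_v/W_v=\{\pm1\}.$$

Fix a generic $v_0$ and enlarge $N_*$ to contain $N_{v_0}$. Let $\varphi$ be a Frobenius lift at an $N_*$-special $\iota$ of type (b). By (T),
$$\delta_v(\varphi)=\delta_{v_0}(\varphi)=\delta_{v_0}(c_\infty).$$
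By Chebotarev, such $\varphi$ are dense in $c_\infty G_{N_*}$. Hence $\delta_v$ is trivial on $G_{N_*}$, for every generic $v$.

Now let $\ell\in\mathcal L$ be unramified in $N_*$, and suppose that some $\iota$ above $\ell$ has $W_{v,\iota}=W(C_m)$. Then $\mathfrak g^{\rm der}=\mathfrak{sp}_{2m}$. Since $\mathbf G_\ell$ is unramified, its corresponding $\mathbb Q_\ell$-simple factor is isogenous to $\operatorname{Res}_{k/\mathbb Q_\ell}\mathrm{Sp}_{2m}$, with $k/\mathbb Q_\ell$ unramified.

In $\mathrm{SL}_2\times\mathrm{Sp}_{2m-2}\subset\mathrm{Sp}_{2m}$, take the product of the norm-one torus of a ramified quadratic extension of $k$ with a split maximal torus. Inertia acts on its characters through a single sign change. Extend the corresponding torus to a maximal torus of $\mathbf G_\ell$.

Lemma 6.4 gives a generic $v$ for which $\delta_v$ is nontrivial on the inertia subgroup of $D_\iota$. But that subgroup lies in $G_{N_*}$, a contradiction. ∎

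## 7. Proofs of the main results

**Theorem 7.1.** *Let $\mathcal R$ be an automorphic system of rank $n$ over an imaginary CM field $F$. There is a density-one set $\mathcal L$ such that:*

1. *$r_\iota$ is irreducible for all $\iota$ above $\mathcal L$;*
2. *$\mathcal R$ is uniform on $\mathcal L$;*
3. *if some member of $\mathcal R$ is strongly irreducible, so is every member above $\mathcal L$.*

*If the connected monodromy group above $\mathcal L$ has only simple factors of type $A$, then $\mathcal L$ can be taken to be the set of all primes.*

*Proof.* We argue by induction on $n$, for all $F$ at once. The case $n=1$ is trivial. For $n\ge2$, one of three cases occurs.

**Case 1: some good member is not strongly irreducible.** By Proposition 5.1, $\mathcal R=\operatorname{Ind}_{G_{F_1}}^{G_F}\mathcal S$ with $F_1\ne F$. So (3) is vacuous. The induction hypothesis applies to $\mathcal S$ over a CM extension, and gives a set $\mathcal L$.

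For $\iota$ above $\mathcal L$, the representation $s_\iota$ is irreducible. By regularity it occurs only once in $r_\iota|_{G_{F_1}}$. So in any decomposition of $r_\iota$ it lies in one summand. Since it generates $r_\iota$, we get (1).

Over a finite extension, $\mathcal R$ is a direct sum of conjugates of $\mathcal S$ by elements of $G_F$. So (2) follows from Lemma 3.2. If $\mathcal R$ has only factors of type $A$, so does $\mathcal S$, and $\mathcal L$ can be taken to be all primes.

**Case 2: some good $r_{\iota_0}$ is strongly irreducible, and $\mathfrak g^{\rm der}$ is not simple.** Apply Proposition 5.2 to both factors of a nontrivial decomposition $V=U\otimes U'$. We get
$$r_{\iota_0}|_{G_{F^\flat}}\cong s\otimes s'\otimes\chi ,$$
with $s$ and $s'$ strongly irreducible of dimension less than $n$. The character $\chi$ occurs in $r_{\iota_0}\otimes(s\otimes s')^\vee$. So it is de Rham, and comes from an algebraic Hecke character.

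By (F4) and Chebotarev, there are compatible systems with
$$r_\iota|_{G_{F^\flat}}\cong s_\iota\otimes s'_\iota\otimes\chi_\iota\quad\text{for all }\iota .$$
By induction, $(s_\iota)$ and $(s'_\iota)$ are uniform and strongly irreducible above a common density-one set $\mathcal L$. Lemma 3.2 gives (2).

Let $\iota$ lie above $\mathcal L$. No simple ideal of the monodromy algebra of $s_\iota\oplus s'_\iota$ acts nontrivially on both summands. Otherwise there would be a root $\alpha$, weights $\omega,\omega-\alpha$ of $s_\iota$, and weights $\omega',\omega'-\alpha$ of $s'_\iota$. The weight $\omega+\omega'-\alpha$ would then occur twice in the tensor product, contradicting regularity.

So $s_\iota\otimes s'_\iota$ is an external tensor product of irreducible modules, and $r_\iota$ is strongly irreducible. This proves (1) and (3). If $\mathcal R$ has only factors of type $A$, so do both tensor factors, and again $\mathcal L$ can be taken to be all primes.

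**Case 3: neither of the above.** Then Theorem 6.1 applies, and gives (1), (2) and (3).

Suppose in addition that $\mathfrak g^{\rm der}=\mathfrak{sl}_m$ at some $\iota_0$ above $\mathcal L$. By (F8), $V=\mathbb S(U)$, where $\dim U=m$ and $\mathbb S$ is a symmetric or exterior power. As in Case 2, Proposition 5.2 and (F4) give compatible systems with
$$r_\iota|_{G_{F^\flat}}\cong\mathbb S(s_\iota)\otimes\chi_\iota\quad\text{for all }\iota .$$

The monodromy group of $s_{\iota_0}$ has semisimple rank $m-1$. By (F2) the same holds for every $s_\iota$. The only connected semisimple subgroup of $\mathrm{GL}_m$ of rank $m-1$ is $\mathrm{SL}_m$. Hence every $r_\iota$ is strongly irreducible. Moreover, $\Phi_{v,\iota}(\mathcal R)$ is the set of ratios $\neq1$ of Frobenius eigenvalues of $s_\iota$, which does not depend on $\iota$. ∎

**Proof of Theorems A and B.** For imaginary $F$, irreducibility and the conjugacy of the groups $G_\iota^\circ$ follow from Theorem 7.1 and Lemma 3.2.

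For totally real $F$, choose an imaginary quadratic field that is ramified at a prime above which $F$ and $\pi$ are unramified. The base change of $\pi$ to the compositum is cuspidal [AC], regular algebraic and polarizable. Irreducibility and uniformity over the compositum imply the same over $F$, and $G_\iota^\circ$ is unchanged.

In both cases, residual irreducibility follows from (F3), after shrinking $\mathcal L$ by a set of density zero. ∎

**Proof of Corollary C.** By [PT, Thm. 2.1 and the proof of Cor. 2.3], the system $H^i(X_{\overline F},\mathbb Q_\ell)$ becomes a direct sum of automorphic systems over a finite CM extension. Each summand is uniform on a set of density one. Apply Lemma 3.2. ∎
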